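\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,bm,enumitem,times}
\usepackage[letterpaper,margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\pone}{{\mathbb P}^1}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\SHS}{\mathrm{SH}^{S^1}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Emb}{\mathrm{Emb}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\colim}{\operatorname{colim}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\bpi}{\bm{\pi}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Si}{\Sigma^{\infty}_{S^1}}
\newcommand{\Oi}{\Omega^{\infty}_{S^1}}
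\newcommand{\os}{\omega^{\infty}\sigma^{\infty}}
\newcommand{\weq}{\simeq}
\renewcommand{\setminus}{\smallsetminus}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
\newtheorem{entry}[theorem]{}
\numberwithin{equation}{subsection}

\begin{document}
\title{{\bf On $\pone$-stabilization and general position}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the Freudenthal suspension theorem for $\pone$-suspension, due to Asok, Bachmann and Hopkins. Its core is a dimension count: after a generic affine-linear perturbation, the support of a framed correspondence with values in a $q$-fold $\pone$-suspension embeds in the source away from codimension $2q$. Beyond the foundations of motivic homotopy theory over a field, we use only the Garkusha--Panin model for infinite $\pone$-loop spaces, on which the original proof also depends. The argument works over every perfect field, without inverting the characteristic, and it includes weight one.
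\end{abstract}

\begin{footnotesize}
\tableofcontents
\end{footnotesize}

\section{Introduction}

The range in the classical Freudenthal suspension theorem has a geometric explanation, which goes back to Pontryagin \cite{Pon}. A stable map from a manifold $U$ to $S^q$ is described by a framed submanifold $Z \subset U \times {\mathbb R}^n$ of codimension $n+q$. If $Z$ is in general position, then the projection $Z \to U$ is an embedding away from codimension $2q$. Stable and unstable maps therefore begin to differ at about twice the connectivity of the target. The same fact is visible in the configuration space models for $\Omega^\infty\Sigma^\infty X$ of May and Segal \cite{May,Seg}: configurations of at most one point give $X$, and the rest is built from higher smash powers of $X$.

In the motivic homotopy theory of Morel and Voevodsky \cite{MV} the spheres $S^{p,q} = S^{p-q} \wedge \Gm^{\wedge q}$ have a weight $q$ as well as a connectivity $p-q$. Morel proved a suspension theorem for $S^1$ \cite[Theorem 6.61]{MField}. For $\pone \weq S^{2,1}$, his computations show that connectivity alone is not a sufficient hypothesis. Asok, Bachmann and Hopkins found the right one \cite{ABH}. Following Dror Farjoun \cite{Far}, they consider the class $O(S^{p,q})$ of \emph{weakly $S^{p,q}$-cellular} spaces, namely those that become contractible when $S^{p,q}$ is nullified, and they estimate the fiber of stabilization in these terms. Their theorem implies Murthy's splitting conjecture in characteristic $0$; for later uses see \cite{ABHsurvey}. They also raise the question of a simpler proof \cite[Remark 4]{ABH}. We give one, along the lines of the topological argument above.

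\begin{thmintro}[See Theorem~\ref{thm:main}]
\label{thmintro:main}
Let $k$ be a perfect field, let $p,q$ be integers with $p-q \geq 2$ and $q \geq 1$, and put $a = \min(2p-1,p+2q-1)$. For every pointed motivic space $\X \in O(S^{p,q})$ over $k$,
\[
\fib(\X \longrightarrow \Omega^{2,1}\Sigma^{2,1}\X) \in O(S^{a,2q}).
\]
\end{thmintro}

\begin{remintro}
In \cite[Theorems 1 and 6.3.1]{ABH} this is proved for $q \geq 2$, assuming in positive characteristic that the characteristic acts invertibly on the homotopy sheaves of $\X$. The case $q=1$ is anticipated in \cite[Remark 2]{ABH} on the basis of unpublished work of Morel, which we do not need. At the characteristic, Bachmann and Hopkins have recently computed the homology of certain $\pone$-loop spaces by different methods, using affine Grassmannians and norms \cite{BH}.
\end{remintro}

\subsection*{Overview of the proof}

The proof in \cite{ABH} starts from an estimate for motivic Eilenberg--Mac Lane spaces, obtained from the geometry of symmetric powers. Passing from there to arbitrary spaces takes the convergence of the slice tower (hence the norm residue theorem), real \'etale homotopy theory, the homotopy coniveau tower \cite{Lev}, the conservativity of $\Gm$-stabilization \cite{BY,Bac}, and refined Postnikov towers. None of these appears below. We instead estimate the unit map $\X \to Q\X = \Omega^\infty_{\pone}\Sigma^\infty_{\pone}\X$ directly, in three steps.

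First, take $\X = S^{2q,q} \wedge Y_+$ with $Y$ smooth. By a theorem of Garkusha and Panin \cite{GP}, $Q\X$ is modeled by Voevodsky's sheaf of framed correspondences. A section over $U$ has a support $Z \subset \A^n_U$, which is finite over $U$ and is cut out by $n+q$ equations. If we add a generic affine-linear map to the equations, then $Z \to U$ becomes a closed immersion away from codimension $2q$. This perturbation is functorial, so only the correspondences with embedded support matter in weights and degrees below $2q$. These can be linearized, and they form a Thom space over a Stiefel variety that agrees with $\X$ in the same range. This is Section~\ref{s:geometry}, the heart of the paper. Its closest motivic precedents are Voevodsky's filtration of Eilenberg--Mac Lane spaces by degree \cite{VZero} and the refinement in \cite[\S 5]{ABH}. Those arguments meet singular quotient varieties, whereas ours takes place on smooth schemes.

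Second, we extend the estimate by colimits to all $S^1$-spectra of weight at least $q$. This is Theorem~\ref{thm:stable}, and it accounts for the bound $p+2q-1$.

Third, we return to spaces, which accounts for the bound $2p-1$. A simply connected space is weakly cellular exactly when certain of its cohomology groups vanish. We can therefore argue as in Serre's theory modulo a class of coefficients \cite{Ser}, with the skeleton filtration of the bar construction as the only tool. Versions of the formal statements in Section~\ref{s:cellularity} are in \cite[\S\S 3--4]{ABH}, and the use of geometric realizations to propagate an estimate also comes from that paper. We prove everything we need, and no result of \cite{ABH} is used.

\begin{remintro}
The theorem of Garkusha and Panin is substantial, but it is not a new dependency. It underlies the recognition principle of \cite{EHKSY}, which enters \cite{ABH} through \cite{BY,Bac}. It supplies a model for $Q\X$ and contains no estimate comparing $Q\X$ with $\X$.
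\end{remintro}

\subsection*{Notation and conventions}

The base field $k$ is always perfect, and $\Sm_k$ is the category of smooth separated $k$-schemes of finite type. Sheaves are Nisnevich sheaves, and limits and colimits are taken in the $\infty$-categorical sense. As in \cite{ABH}, pointed motivic spaces, $S^1$-spectra and $\pone$-spectra are related by adjunctions
\[
\Si: \Spc(k)_* \rightleftarrows \SHS(k) : \Oi, \qquad \sigma^\infty: \SHS(k) \rightleftarrows \SH(k) : \omega^\infty,
\]
and $Q = \Oi\os\Si$. By a \emph{spectrum} we mean an object of $\SHS(k)$, unless we call it ordinary. We often omit motivic localization and $\Si$ from the notation. An object is \emph{$c$-connective} if its homotopy sheaves $\bpi_i$ are trivial for $i<c$. We write $T^q = \A^q/(\A^q \setminus 0) \weq S^{2q,q}$.

\section{Preliminaries on motivic spaces and framed correspondences}
\label{s:preliminaries}

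This section lists the results that we take from the literature. Paragraphs~\ref{par:spectra}--\ref{par:connected} are foundational. Theorem~\ref{thm:GP} is used once, in the proof of Theorem~\ref{thm:thom}.

\subsection{Connectivity and contraction}

\begin{entry}[Spectra]
\label{par:spectra}
The category $\SHS(k)$ consists of the $\aone$-invariant sheaves of ordinary spectra, and it is closed under limits and colimits of such sheaves. The objects $U_+$, for $U \in \Sm_k$, are compact both here and in $\Spc(k)_*$. By \cite{MStable}, Postnikov truncation defines a $t$-structure on $\SHS(k)$. Its connective part is generated under colimits and extensions by the $U_+$. Its heart is the category of strictly $\aone$-invariant sheaves $\M$, and we write $H\M$ for the corresponding spectrum. A spectrum with trivial homotopy sheaves is zero. By \cite[Lemma 4.3.11]{MIntro},
\[
\bpi_i(\Omega^{1,1}E) \cong \bpi_i(E)_{-1},
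\]
where $\M_{-1}(U) = \ker(\M(U \times \Gm) \to \M(U \times 1))$ is the contraction. Its iterates are written $\M_{-w}$.

The functors $\Omega^{1,1}$ and $\omega^\infty$ preserve colimits, and $\os E \weq \colim_n \Omega^{n,n}\Sigma^{n,n}E$. Hence $\os$ preserves colimits and connectivity. The infinite loop space functor preserves geometric realizations of ordinary connective spectra \cite[Proposition 1.4.3.9]{HA}. Applying this on stalks shows that $Q$ preserves geometric realizations.
\end{entry}

\begin{entry}[Spaces]
\label{par:spaces}
Motivic localization preserves $c$-connectivity. If $\X$ is a pointed motivic space, then $B\bpi_1\X$ is a motivic space and $\bpi_i\X$ is strictly $\aone$-invariant for $i \geq 2$. If $\X$ is connected, then so is $\Omega^{1,1}\X$, and $\bpi_i(\Omega^{1,1}\X) \cong \bpi_i(\X)_{-1}$. These results are in \cite[Theorems 6.1, 6.13, 6.38 and Corollary 6.2]{MField}; over finite fields, they and those of Paragraph~\ref{par:spectra} use \cite{HK}.
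\end{entry}

\begin{entry}[Connectedness]
\label{par:connected}
A pointed motivic space $\X$ is connected if every map from $\X$ to an $\aone$-invariant sheaf of sets is constant. Indeed, $\bpi_0\X$ and its universal $\aone$-invariant quotient have the same sections over finitely generated field extensions of $k$ \cite{BRS}, and $\X$ is connected if all these sets of sections are trivial \cite[Lemma 6.1.3]{MStable}. We need this only because connectedness is not part of the definition of weak cellularity.
\end{entry}

\subsection{Framed correspondences}

\begin{entry}[Germs]
\label{par:germs}
An \emph{\'etale neighborhood} of a closed subscheme $Z \subset U$ is an \'etale map $W \to U$ that is an isomorphism over $Z$. It is then an isomorphism over every infinitesimal thickening of $Z$. If $U$ is affine, the affine neighborhoods are cofinal \cite[Appendix A]{EHKSY}. A \emph{germ along $Z$} is a morphism defined on some $W$, taken up to refinement of $W$.

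Let $S$ be closed in a smooth scheme $L$. By Voevodsky's lemma \cite[Lemma 3.2]{GP}, a section over $U$ of the pointed sheaf $L/(L \setminus S)$ is a closed subset $Z \subset U$ together with a germ along $Z$ of a map to $L$ under which $S$ has preimage $Z$.
\end{entry}

\begin{defn}[Voevodsky]
\label{defn:framed}
Fix $q \geq 1$ and $Y \in \Sm_k$. For $n \geq 0$, let $\Fr_n(U)$ be the set of triples $\alpha = (Z,\varphi,g)$, where $Z \subset \A^n_U$ is a closed subset that is finite over $U$, and
\[
(\varphi,g): W \longrightarrow \A^{q+n} \times Y
\]
is a germ along $Z$ with $\varphi^{-1}(0) = Z$. The base point is given by $Z = \emptyset$.
\end{defn}

We call $Z$ the \emph{support} of $\alpha$, and \emph{we always give it the scheme structure defined by $\varphi = 0$}. It is then a closed subscheme of $\A^n_U$, finite over $U$, whose formation commutes with pullback in $U$. We write $x = (x_1,\ldots,x_n)$ for the coordinates on $\A^n$. By Paragraph~\ref{par:germs} we have $\Fr_0 = T^q \wedge Y_+$. Replacing $\varphi$ by $(\varphi,x_{n+1})$ defines a map $\Fr_n \to \Fr_{n+1}$, and $\Fr = \colim_n \Fr_n$ is the sheaf denoted $Fr(-,Y_+ \wedge T^q)$ in \cite{GP}.

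\begin{theorem}[Garkusha--Panin]
\label{thm:GP}
Assume that $k$ is infinite and perfect and that $q \geq 1$. After motivic localization, the map $\Fr_0 \to \Fr$ is equivalent to the unit map $T^q \wedge Y_+ \to Q(T^q \wedge Y_+)$.
\end{theorem}

This is \cite[Theorem 4.1]{GP}, which in characteristic $2$ relies on \cite{DP}. As formulated there, it says that the localized sheaves $Fr(-,Y_+ \wedge T^q)$ form a $\pone$-spectrum that is an $\Omega$-spectrum in positive degrees, and that the canonical map to it from the suspension spectrum of $Y_+$ is a stable equivalence.

\section{Weak cellularity via cohomology}
\label{s:cellularity}

In Section~\ref{ss:test} we express weak cellularity as the vanishing of cohomology groups. In Section~\ref{ss:fibers} we use this to compare fibers with cofibers and to treat $S^1$-loop spaces. Framed correspondences play no role here.

\subsection{A cohomological test}
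\label{ss:test}

\begin{defn}[{\cite[\S 3.1]{ABH}}]
A motivic space is \emph{$S^{p,q}$-null} if it is local for the projections $S^{p,q} \times U \to U$, $U \in \Sm_k$. Write $\mathrm{L}^{p,q}$ for the localization of $\Spc(k)$ onto the $S^{p,q}$-null spaces. The class $O(S^{p,q})$ consists of the spaces $\X$ with $\mathrm{L}^{p,q}\X \weq \ast$. It is convenient to index by connectivity and weight, so we put
\[
O(c,w) := O(S^{c+w,w}).
\]
\end{defn}

\begin{defn}
\label{defn:nu}
For a bounded below spectrum $E$ and a strictly $\aone$-invariant sheaf $\M$, put $H^i(E;\M) = [E,\Sigma^iH\M]$. For an integer $w \geq 0$, set
\[
\nu_w(E) := \inf \{\, i \mid H^i(E;\M) \neq 0 \text{ for some } \M \text{ with } \M_{-w} = 0 \,\} \in {\mathbb Z} \cup \{\infty\}.
\]
Define $\nu_\infty(E)$ in the same way, with no condition on $\M$. We write
\[
E \geq (c,w) \quad \text{if} \quad \nu_\infty(E) \geq c \ \text{ and } \ \nu_w(E) = \infty.
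\]
For a pointed space these symbols refer to its $S^1$-suspension spectrum, that is, to reduced cohomology.
\end{defn}

\begin{entry}[First properties]
\label{par:first}
If $\M = \bpi_iE$ is the lowest nonzero homotopy sheaf of $E$, then truncation gives a nonzero class in $H^i(E;\M)$. Thus $\nu_\infty(E) \geq c$ says exactly that $E$ is $c$-connective. The same holds for a simply connected motivic space. Also $\nu_w \geq \nu_{w+1} \geq \nu_\infty$, and $\nu_0 = \infty$.

The inequality $\nu_w(E) \geq m$ says that the relevant ordinary mapping spectra $\map(E,H\M)$ have homotopy only in degrees $\leq -m$. Consequently this condition on connective spectra, and the condition $E \geq (c,w)$, are stable under colimits, extensions and retracts. Finally,
\[
H^i(S^{c+w,w} \wedge U_+;\M) = H^{i-c}(U;\M_{-w}),
\]
so $S^{c+w,w} \wedge U_+ \geq (c,w)$.
\end{entry}

\begin{lem}
\label{lem:supports}
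If $U \in \Sm_k$ and $B \subset U$ is closed of codimension at least $r$, then $U/(U \setminus B) \geq (r,r)$.
\end{lem}

\begin{proof}
As $k$ is perfect, $B$ has a finite filtration by closed subsets whose successive differences $B_j$ are smooth with trivial normal bundles, of ranks $r_j \geq r$. By homotopy purity \cite[\S 3 Theorem 2.23]{MV}, $U/(U \setminus B)$ is an iterated extension of the objects $T^{r_j} \wedge B_{j+}$.
\end{proof}

\begin{lem}
\label{lem:vanishing}
Let $\mathscr{W}$ be a bounded below spectrum or a pointed simply connected motivic space. If $\mathscr{W} \geq (c,w)$ and $\bpi_i(\mathscr{W})_{-w} = 0$ for all $i \geq c$, then $\mathscr{W}$ is contractible.
\end{lem}

\begin{proof}
Otherwise, let $\M = \bpi_i\mathscr{W}$ be the lowest nonzero homotopy sheaf, so that $H^i(\mathscr{W};\M) \neq 0$. Then $i \geq c$, so $\M_{-w} = 0$. This contradicts $\nu_w(\mathscr{W}) = \infty$.
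\end{proof}

\begin{construction}
\label{cons:cells}
We recall the usual way of killing maps by attaching cells \cite{Far}. Fix $c,w \geq 0$, and let $\X_0$ be a spectrum or a pointed simply connected motivic space. Given $\X_j$, take the wedge of all homotopy classes of maps
\[
\Sigma^iS^{c+w,w} \wedge U_+ \longrightarrow \X_j \qquad (i \geq 0,\ U \in \Sm_k),
\]
and let $\X_{j+1}$ be its cofiber. Put $\X_\infty = \colim_j \X_j$. In the case of spaces we take $c \geq 2$, and then $\X_\infty$ is simply connected. By compactness, every map $\Sigma^iS^{c+w,w} \wedge U_+ \to \X_\infty$ is null. By Paragraphs~\ref{par:spectra} and \ref{par:spaces}, it follows that $\bpi_i(\X_\infty)_{-w} = 0$ for $i \geq c$.

If $\X_0 \geq (c,w)$, then $\X_\infty \geq (c,w)$ too, so $\X_\infty$ is contractible by Lemma~\ref{lem:vanishing}.
\end{construction}

\begin{proposition}
\label{prop:test}
Let $c,w \geq 0$.
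\begin{enumerate}[noitemsep,topsep=1pt]
\item The spectra $E \geq (c,w)$ form the class generated under colimits and extensions by the $S^{c+w,w} \wedge U_+$.
\item If $c \geq 2$, a pointed motivic space $\X$ lies in $O(c,w)$ if and only if it is simply connected and $\X \geq (c,w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) One inclusion is in Paragraph~\ref{par:first}. For the other, note that the fiber of the map $E \to E_\infty$ of Construction~\ref{cons:cells} is built from the generators by colimits and extensions, and that $E_\infty = 0$ if $E \geq (c,w)$.

(2) Suppose that $\X$ is simply connected and $\X \geq (c,w)$. The space $S^{c+w,w} \wedge U_+$ is the cofiber of the $\mathrm{L}^{c+w,w}$-equivalence $U \to S^{c+w,w} \times U$. So it lies in $O(c,w)$, as do wedges of suspensions of such spaces. Hence $\X \to \X_\infty \weq \ast$ is an $\mathrm{L}^{c+w,w}$-equivalence.

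Conversely, let $\X \in O(c,w)$, so that every pointed map from $\X$ to an $S^{c+w,w}$-null space is null. Since $S^{c+w,w}$ is simply connected, every $1$-truncated motivic space is $S^{c+w,w}$-null. Thus $\X$ is connected by Paragraph~\ref{par:connected}, and it is simply connected because $\X \to B\bpi_1\X$ is null. If $i<c$ or $\M_{-w} = 0$, then $\Omega^{c+w,w}K(\M,i) \weq \ast$. In that case the group object $K(\M,i)$ is $S^{c+w,w}$-null, and so $H^i(\X;\M) = 0$.
\end{proof}

\begin{lem}
\label{lem:smash}
Let $E$ and $E'$ be connective spectra.
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $E \geq (c,w)$ and $E' \geq (c',w')$ with $c,c' \geq 0$, then $E \wedge E' \geq (c+c',w+w')$.
\item For $0 \leq w \leq \infty$ we have $\nu_w(E \wedge E') \geq \nu_w(E) + \nu_\infty(E')$.
\end{enumerate}
\end{lem}

\begin{proof}
Point (1) holds for the generators in Proposition~\ref{prop:test}(1), hence in general.

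For (2), by shifting and passing to generators, it suffices to show that $\nu_w(E \wedge U_+) \geq \nu_w(E)$. We have $H^i(E \wedge U_+;\M) = [E,\Sigma^iK]$, where $K$ is the internal mapping spectrum from $U_+$ to $H\M$. The sheaves $\bpi_jK$ vanish for $j>0$. If $\M_{-w} = 0$, then $\Omega^{w,w}K = 0$, so $(\bpi_jK)_{-w} = 0$ for all $j$. For $i < \nu_w(E)$, the groups $H^{i+j}(E;\bpi_jK)$ therefore all vanish. As $E$ is connective, only finitely many Postnikov layers of $K$ contribute to $[E,\Sigma^iK]$, so this group vanishes too.
\end{proof}

\subsection{Fiber sequences and loop spaces}
\label{ss:fibers}

\begin{proposition}
\label{prop:fibers}
Let $\mathscr{E} \to \mathscr{B}$ be a map of pointed motivic spaces with fiber $\mathscr{F}$ and cofiber $\mathscr{C}$, and assume that $\mathscr{B}$ is simply connected.
\begin{enumerate}[noitemsep,topsep=1pt]
\item For $0 \leq w \leq \infty$ we have $\nu_w(\mathscr{C}) = \nu_w(\mathscr{F})+1$. In particular,
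\[
\nu_w(\mathscr{B}) = \nu_w(\Omega\mathscr{B})+1 \qquad \text{and} \qquad \nu_w(\mathscr{E}) \geq \min(\nu_w(\mathscr{F}),\nu_w(\mathscr{B})).
\]
\item If $\mathscr{B} \geq (c+1,w)$ with $c \geq 0$, then $\cof(\Sigma\Omega\mathscr{B} \to \mathscr{B}) \geq (2c+2,2w)$.
\item If $\mathscr{E}$ is also simply connected and $\mathscr{C} \geq (c+1,w)$ with $c \geq 2$, then $\mathscr{F} \in O(c,w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathscr{G} = \Omega\mathscr{B}$. In the $\infty$-topos of sheaves, the connected object $\mathscr{B}$ is the realization of the \v{C}ech nerve $\mathscr{G}^{\times \bullet}$ of its base point. Pulling back, $\mathscr{E}$ is the realization of $\mathscr{G}^{\times \bullet} \times \mathscr{F}$. The degeneracies insert the base point of $\mathscr{G}$, so the skeleton filtrations of $\mathscr{E}_+$ and $\mathscr{B}_+$ have layers $\Sigma^r\mathscr{G}^{\wedge r} \wedge \mathscr{F}_+$ and $\Sigma^r\mathscr{G}^{\wedge r}$. Taking cofibers, we get an exhaustive filtration of $\mathscr{C}$ that begins with the canonical map $\Sigma\mathscr{F} \to \mathscr{C}$. The cofiber $\mathscr{D}$ of this map is then filtered with layers
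\begin{equation}
\label{eq:layers}
\Sigma^{r+1}\mathscr{G}^{\wedge r} \wedge \mathscr{F}, \qquad r \geq 1.
\end{equation}

(1) Let $m = \nu_w(\mathscr{F})$. Since $\mathscr{G}$ is connected, Lemma~\ref{lem:smash}(2) gives $\nu_w(\mathscr{D}) \geq m+3$. So $H^i(\mathscr{C};\M) \cong H^i(\Sigma\mathscr{F};\M)$ for $i \leq m+1$ and all $\M$ allowed in the definition of $\nu_w$. Hence $\nu_w(\mathscr{C}) = m+1$, also when $m = \infty$. The two consequences follow by taking $\mathscr{E} = \ast$, and from the cofiber sequence of spectra $\Sigma^{-1}\mathscr{C} \to \mathscr{E} \to \mathscr{B}$.

(2) Take $\mathscr{E} = \ast$. Then $\mathscr{F} = \mathscr{G} \geq (c,w)$ by (1). By Lemma~\ref{lem:smash}(1), every layer \eqref{eq:layers} is $\geq (2c+2,2w)$.

(3) By (1) we have $\mathscr{F} \geq (c,w)$. The space $\mathscr{F}$ is connected, and $\bpi_1\mathscr{F}$ is the cokernel of $\bpi_2\mathscr{E} \to \bpi_2\mathscr{B}$, hence strictly $\aone$-invariant. Since $H^1(\mathscr{F};\bpi_1\mathscr{F}) = 0$, we get $\bpi_1\mathscr{F} = 0$. Now apply Proposition~\ref{prop:test}(2).
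\end{proof}

\begin{proposition}
\label{prop:loops}
Let $c \geq 1$ and $w \geq 0$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item If $E \geq (c,w)$ is a spectrum, then $\Oi E \geq (c,w)$.
\item If $\X \geq (c,w)$ is a pointed motivic space, then $\cof(\X \to \Oi\Si\X) \geq (2c,2w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $E \geq (c,w)$. The space $\mathscr{E}_m = \Oi\Sigma^mE$ is $(c+m)$-connective, and $E = \colim_m \Sigma^{-m}\Si\mathscr{E}_m$. The transition maps are shifts of the counits $\Sigma\Omega\mathscr{E}_{m+1} \to \mathscr{E}_{m+1}$. By Proposition~\ref{prop:fibers}(2) in weight $0$, the map $\Sigma^{-m}\Si\mathscr{E}_m \to E$ thus has $(2c+m+1)$-connective cofiber. Since $\nu_w(E) = \infty$, Proposition~\ref{prop:fibers}(1) gives
\[
\nu_w(\mathscr{E}_0) = \nu_w(\mathscr{E}_m) - m \geq 2c+m.
\]
This holds for every $m$, which proves (1).

We now know that $\mathscr{E}_m \geq (c+m,w)$ for all $m$. Using Proposition~\ref{prop:fibers}(2) again, this time in weight $w$, we find that the counit $\Si\Oi E \to E$ has cofiber $\geq (2c+1,2w)$, hence fiber $\geq (2c,2w)$. For $E = \Si\X$, the map in (2) induces a section of this counit. The cofiber of the section is the fiber of the counit.
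\end{proof}

\section{Geometry of framed correspondences}
\label{s:geometry}

Fix $q \geq 1$, $Y \in \Sm_k$ and a level $n \geq 1$, and put $N = q+n$. Let $\Emb_n \subset \Fr_n$ be the subpresheaf of those correspondences for which $Z \to U$ is a closed immersion. It contains the image of $\Fr_0$. We estimate $\Fr_n/\Emb_n$ in Section~\ref{ss:generalposition} and $\Emb_n/\Fr_0$ in Section~\ref{ss:linearization}. Section~\ref{ss:cofiber} combines the two estimates. Throughout, $\Aff$ denotes the affine space of affine-linear maps $\ell: \A^n \to \A^N$.

\subsection{General position}
\label{ss:generalposition}

\begin{entry}[The double locus]
For $\alpha \in \Fr_n(U)$ with support $\pi: Z \to U$, let $B(\alpha) \subset U$ be the support of the cokernel of $\mathscr{O}_U \to \pi_*\mathscr{O}_Z$. This is the closed set of points over which the fiber of $Z$ has degree at least $2$. Its formation commutes with pullback, and it is empty exactly when $\alpha \in \Emb_n(U)$. In other words,
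\begin{equation}
\label{eq:open}
U \times_{\Fr_n} \Emb_n = U \setminus B(\alpha).
\end{equation}
For a given $\alpha$ the set $B(\alpha)$ may be all of $U$. We will place $\alpha$ in a canonical family whose double locus is small.
\end{entry}

\begin{entry}[The parameter space]
\label{par:henselian}
For smooth affine $U$, let $\tilde U$ be the henselization of $U \times \Aff$ along $U = U \times 0$. This is the limit of the affine \'etale neighborhoods $U'$ of $U \times 0$. It is functorial in $U$, as is the closed immersion $U \to \tilde U$. Definition~\ref{defn:framed} makes sense over $\tilde U$, and $\Fr_n(\tilde U) = \colim_{U'} \Fr_n(U')$ because all the data are finitely presented.

We use two properties of henselian pairs \cite[Chapitre XI]{Ray}. First, the ideal of $U$ lies in the Jacobson radical. Thus, if $F$ is a finite $\tilde U$-scheme, \emph{the only open subset of $F$ containing $F|_U$ is $F$}. Second, every open and closed subset of $F|_U$ lifts to an open and closed subset of $F$.
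\end{entry}

\begin{lem}
\label{lem:perturb}
There are maps $\Fr_n(U) \to \Fr_n(\tilde U)$, $\alpha \mapsto \tilde\alpha$, natural in the smooth affine scheme $U$, with the following properties.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The restriction of $\tilde\alpha$ to $U$ is $\alpha$.
\item On all sufficiently small neighborhoods $U'$, the element $\tilde\alpha$ is represented by compatible elements $\alpha' \in \Fr_n(U')$ such that $B(\alpha')$ has codimension at least $2q$ in $U'$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\alpha = (Z,\varphi,g)$ be defined on an affine neighborhood $W$. Let $Z' \subset W \times_U \tilde U$ be the zero scheme of $\varphi + \ell(x)$, where $\ell$ is the universal affine-linear map. Then $Z'|_U = Z$.

We first isolate the part of $Z'$ near $Z$. The quasi-finite locus of $Z' \to \tilde U$ is open and contains $Z$. By Zariski's main theorem it is an open subscheme of a finite $\tilde U$-scheme $F$. The subset $Z \subset F|_U$ is open, and it is closed because $Z$ is finite over $U$. Let $\tilde Z \subset F$ be an open and closed lift. By Paragraph~\ref{par:henselian}, $\tilde Z$ lies in $Z'$, and it is the unique open subscheme of $Z'$ that contains $Z$ and is finite over $\tilde U$.

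The map $\tilde Z \to \A^n_{\tilde U}$ is a closed immersion over $U$, hence a closed immersion by Nakayama's lemma. The preimage $Z''$ in $W \times_U \tilde U$ of this closed subscheme is \'etale over $\tilde Z$, so the section $\tilde Z \subset Z''$ is open. Remove the closed sets $Z' \setminus \tilde Z$ and $Z'' \setminus \tilde Z$ from $W \times_U \tilde U$. What remains is an \'etale neighborhood of $\tilde Z \subset \A^n_{\tilde U}$ on which $\varphi+\ell$ cuts out $\tilde Z$. We set
\[
\tilde\alpha = (\tilde Z,\ \varphi+\ell,\ g).
\]
If $W_1 \to W$ is a refinement, the resulting scheme $\tilde Z_1$ maps into $\tilde Z$ by Paragraph~\ref{par:henselian}. This map is an \'etale closed immersion whose image contains $Z$, so it is an isomorphism. Thus $\tilde\alpha$ does not depend on $W$. The uniqueness of $\tilde Z$ gives naturality in $U$, and (1) is clear.

For (2) we may assume that $U$ is connected. Over a small enough $U'$, the element $\tilde\alpha$ descends to some $\alpha'$ whose support is an open subscheme of the zero scheme of $\varphi+\ell$ in $W \times_U U'$. A geometric fiber of this support that has degree at least $2$ contains either two distinct points of $\A^n$, or a point with a nonzero tangent vector. So $B(\alpha')$ lies over the union of the images in $U \times \Aff$ of the schemes
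\[
\begin{split}
R_1 &= \{(z,z',\ell) \in (W \times_U W) \times \Aff \mid x(z) \neq x(z'),\ (\varphi+\ell)(z) = (\varphi+\ell)(z') = 0\}, \\
R_2 &= \{(z,[v],\ell) \in W \times {\mathbb P}^{n-1} \times \Aff \mid (\varphi+\ell)(z) = 0,\ \partial_v(\varphi+\ell)(z) = 0\}.
\end{split}
\]
Here $\partial_v$ is the derivative in the direction $v$, taken in the \'etale coordinates $x$ on $W$ over $U$. An affine-linear map can be prescribed freely at two distinct points. It can also be prescribed freely at one point together with its derivative in one direction. In both cases we have therefore imposed $2N$ independent conditions on $\ell$, over a base of dimension at most $\dim U + 2n$. Hence
\[
\dim R_i \leq \dim U + 2n + \dim \Aff - 2N = \dim(U \times \Aff) - 2q.
\]
The closures of the two images have codimension at least $2q$. So do their preimages in any scheme \'etale over $U \times \Aff$, which proves (2).
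\end{proof}

\begin{proposition}
\label{prop:generalposition}
We have $\Fr_n/\Emb_n \geq (2q,2q)$.
\end{proposition}

\begin{proof}
Let $\mathcal{I}$ be the category of pairs $(U,\alpha)$ with $U$ smooth affine and $\alpha \in \Fr_n(U)$. The map of presheaves $\colim_{\mathcal{I}} U \to \Fr_n$ is an equivalence on affine schemes, hence on stalks. By \eqref{eq:open} and universality of colimits, the same is true of $\colim_{\mathcal{I}} (U \setminus B(\alpha)) \to \Emb_n$. So for a strictly $\aone$-invariant sheaf $\M$,
\[
P := \map(\Fr_n/\Emb_n,H\M) \weq \lim_{\mathcal{I}^{\mathrm{op}}} K, \qquad \text{where } K(U,\alpha) := \map(U/(U \setminus B(\alpha)),H\M).
\]

Extend $K$ to pro-objects of $\mathcal{I}$ by filtered colimits. The limit cone then extends to a natural transformation from the constant functor $P$ to $K$ on $\mathrm{Pro}(\mathcal{I})^{\mathrm{op}}$. Lemma~\ref{lem:perturb} provides a functor $(U,\alpha) \mapsto (\tilde U,\tilde\alpha)$ from $\mathcal{I}$ to $\mathrm{Pro}(\mathcal{I})$ and a natural map $(U,\alpha) \to (\tilde U,\tilde\alpha)$. Thus the limit cone factors, naturally in $(U,\alpha)$, as
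\[
P \longrightarrow K(\tilde U,\tilde\alpha) \longrightarrow K(U,\alpha).
\]
It follows that $P$ is a retract of $\lim_{\mathcal{I}^{\mathrm{op}}} K(\tilde U,\tilde\alpha)$.

By Lemmas~\ref{lem:perturb}(2) and \ref{lem:supports}, the ordinary spectrum $K(\tilde U,\tilde\alpha) = \colim_{U'} K(U',\alpha')$ has homotopy only in degrees $\leq -2q$, and it vanishes if $\M_{-2q} = 0$. Both properties pass to limits and retracts, so they hold for $P$.
\end{proof}

\subsection{Linearization}
\label{ss:linearization}

Let $\St$ be the Stiefel variety of injective linear maps $\A^n \to \A^N$, pointed by $x \mapsto (0,x)$. Let $L = \St \times \A^N \subset \Aff$ be the open subscheme of injective affine-linear maps. Those that have a zero form a subbundle $S \cong \St \times \A^n$ of the trivial vector bundle $L \to \St$. Consider the pointed sheaf
\[
\Theta := (L \times Y)/((L \setminus S) \times Y).
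\]
By Paragraph~\ref{par:germs}, a section of $\Theta$ over $U$ is given by a map $(\ell,y): U' \to L \times Y$, where $U'$ is an \'etale neighborhood of a closed subset of $U$ that equals $\ell^{-1}(S)$. The zero scheme of $\ell$ in $\A^n_{U'}$ projects isomorphically onto $\ell^{-1}(S)$. Taking $\varphi = \ell$ and $g = y$ therefore defines a map
\[
\iota: \Theta \longrightarrow \Emb_n.
\]
The map $\Fr_0 \to \Emb_n$ factors through $\iota$, by way of the map $\A^q \to L$ that sends $b$ to $x \mapsto (b,x)$.

The next proof replaces a framing by its first-order Taylor expansion. This is a familiar device; compare the passage from equations to normal framings in \cite[\S 2]{EHKSY}.

\begin{lem}
\label{lem:linearize}
The map $\iota$ is a motivic equivalence.
\end{lem}

\begin{proof}
We first choose a center for the expansion. Let $\Emb'_n(U)$ be the set of pairs $(\alpha,s)$, where $\alpha \in \Emb_n(U)$ and $s: U \to \A^n$ is a map whose graph contains the scheme $Z$. Suppose that $U$ is affine and $\alpha \in \Emb_n(U)$. Such a map $s_0$ exists, because the functions $x_i$ on the closed subscheme $Z \subset U$ extend to $U$. The homotopy $(1-t)s+ts_0$ then shows that $U \times_{\Emb_n} \Emb'_n \to U$ is an $\aone$-homotopy equivalence. Up to local equivalence, every presheaf is a colimit of smooth affine schemes. By universality of colimits, $\Emb'_n \to \Emb_n$ and its pullback $\Theta' \to \Theta$ along $\iota$ are motivic equivalences. It remains to show that $\iota': \Theta' \to \Emb'_n$ is an $\aone$-homotopy equivalence.

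Let $((Z,\varphi,g),s) \in \Emb'_n(U)$, with $(\varphi,g)$ defined on $W$. The pullback of $W$ along the graph of $s$ is an \'etale neighborhood $U'$ of $Z$ in $U$. Over $U'$ we can define
\[
\ell(x) = \varphi(s) + d\varphi(s) \cdot (x-s), \qquad y = g(s),
\]
where $d\varphi$ is the Jacobian matrix with respect to $x$. Let $J$ be the ideal of $Z$ in $\A^n_U$. On a small \'etale neighborhood of $Z$, the components of $\varphi$ generate $J$, and those of $\varphi-\ell$ lie in $(x-s)^2 \subset J^2$. By Nakayama's lemma,
\[
\varphi_t := (1-t)\varphi + t\ell
\]
cuts out the scheme $Z \times \aone$ in a neighborhood of $Z \times \aone$.

The matrix $d\varphi(s)$ is injective at the points of $Z$, because $Z \to U$ is unramified. After shrinking $U'$, we thus have a map $\ell: U' \to L$. By the case $t=1$ above, $Z$ is open and closed in $\ell^{-1}(S)$, and after shrinking $U'$ again the two are equal. So $((\ell,y),s)$ is a section of $\Theta'$. The germ of $(\ell,y)$ is independent of all choices and commutes with pullback. We obtain a map $\rho: \Emb'_n \to \Theta'$, and $\rho\iota'$ is the identity.

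Finally, the map $h: \A^n_U \times \aone \to \A^n_U$ given by $h(x,t) = (1-t)x+ts$ restricts to the projection $Z \times \aone \to Z$. Hence $g \circ h$ is a well-defined germ along $Z \times \aone$. The element
\[
((Z \times \aone,\ \varphi_t,\ g \circ h),\ s) \in \Emb'_n(U \times \aone)
\]
is natural in $U$, and it is an $\aone$-homotopy from the identity to $\iota'\rho$.
\end{proof}

\begin{proposition}
\label{prop:embedded}
We have $\cof(\Fr_0 \to \Emb_n) \geq (2q,2q)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:linearize} we may replace $\Emb_n$ by $\Theta$. Let $\xi$ be the pullback to $\St \times Y$ of the quotient of the vector bundle $L$ by the subbundle $S$. It has rank $q$ and trivial determinant. The projection $L \times Y \to \xi$ is a Zariski locally trivial $\A^n$-bundle, so $\Theta \weq \Th(\xi)$. Under this equivalence, $\Fr_0 \to \Theta$ is the map $\Th(\xi|_Y) \to \Th(\xi)$ given by the base point of $\St$.

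We use the Thom isomorphism for strictly $\aone$-invariant sheaves (compare \cite[Chapter 5]{MField}), whose proof we recall. Consider the sheaf of ordinary spectra $U \mapsto \map(\Th(\xi|_U),H\M)$ on the site of smooth $k$-schemes equipped with a map to $\St \times Y$. A local trivialization of $\xi$ identifies it with $\Sigma^{-q}H\M_{-q}$. So it has a single homotopy sheaf, which is a twisted form of $\M_{-q}$. We may take the transition matrices in $\mathrm{SL}_q$. Locally they are products of elementary matrices, hence $\aone$-homotopic to the identity, so they act trivially on $\M_{-q}$. Our sheaf is therefore globally equivalent to $\Sigma^{-q}H\M_{-q}$.

Consequently the map $H^i(\Theta;\M) \to H^i(\Fr_0;\M)$ is the split surjection
\[
H^{i-q}(\St \times Y;\M_{-q}) \longrightarrow H^{i-q}(Y;\M_{-q}),
\]
and $H^i(\Theta/\Fr_0;\M) \cong H^{i-q}(\St \wedge Y_+;\M_{-q})$. The complement of $\St$ in the space $\A^{nN}$ of all matrices has codimension $N-n+1 = q+1$. By Lemma~\ref{lem:supports},
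\[
\Sigma \St \wedge Y_+ \weq (\A^{nN} \times Y)/(\St \times Y) \geq (q+1,q+1),
\]
so $\St \wedge Y_+ \geq (q,q)$. Hence $H^i(\Theta/\Fr_0;\M)$ vanishes if $i<2q$ or if $\M_{-2q} = 0$.
\end{proof}

\subsection{The cofiber of the unit map}
\label{ss:cofiber}

\begin{theorem}
\label{thm:thom}
For $q \geq 1$ and $Y \in \Sm_k$,
\[
\cof(T^q \wedge Y_+ \longrightarrow Q(T^q \wedge Y_+)) \geq (2q,2q).
\]
\end{theorem}

\begin{proof}
Propositions~\ref{prop:generalposition} and \ref{prop:embedded} give $\cof(\Fr_0 \to \Fr_n) \geq (2q,2q)$ for all $n \geq 1$. Passing to the colimit, $\cof(\Fr_0 \to \Fr) \geq (2q,2q)$. If $k$ is infinite, Theorem~\ref{thm:GP} finishes the proof.

Suppose that $k$ is finite, of characteristic $e$. The union $k'$ of the rational function fields $k(t^{1/e^r})$ is infinite and perfect. It is essentially smooth over $k$. So base change to $k'$ commutes with colimits, with $\Si$ and $Q$, with homotopy sheaves and with contractions, and sections over $U_{k'}$ are computed as filtered colimits \cite[Appendix A]{Hoy}. For $\M$ strictly $\aone$-invariant and $V \subset \aone$ open and dense, the map $\M(U) = \M(U \times \aone) \to \M(U \times V)$ is injective by Lemma~\ref{lem:supports}. Hence $\M(U) \to \M_{k'}(U_{k'})$ is injective, and base change to $k'$ is conservative on spectra.

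Let $C$ be the suspension spectrum of the cofiber in the statement. Apply Construction~\ref{cons:cells} to $C$, with $c=w=2q$. The fiber of $C \to C_\infty$ is built from the $T^{2q} \wedge U_+$ by colimits and extensions, so it is $\geq (2q,2q)$ over both $k$ and $k'$. By the case already proved, $(C_\infty)_{k'} \geq (2q,2q)$, and Lemma~\ref{lem:vanishing} gives $(C_\infty)_{k'} = 0$. Thus $C_\infty = 0$ and $C \geq (2q,2q)$.
\end{proof}

\section{The fiber of the unit map}
\label{s:main}

What remains is formal. Section~\ref{ss:stable} extends Theorem~\ref{thm:thom} to $S^1$-spectra, and Section~\ref{ss:main} deduces the suspension theorem. Section~\ref{ss:consequences} records what the estimates say about homotopy sheaves.

\subsection{Stabilization of $S^1$-spectra}
\label{ss:stable}

\begin{theorem}
\label{thm:stable}
Let $c \geq 0$ and $q \geq 1$. If $E \geq (c,q)$ is a spectrum, then
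\[
\cof(E \longrightarrow \os E) \geq (c+q,2q).
\]
\end{theorem}

\begin{proof}
This cofiber is an exact, colimit-preserving functor of $E$. By Proposition~\ref{prop:test}(1) and a shift, we may assume that $c=q$ and $E = \Si\X$, where $\X = T^q \wedge Y_+$.

For a pointed motivic space $\mathscr{Y}$, put $C(\mathscr{Y}) = \Si\cof(\mathscr{Y} \to Q\mathscr{Y})$. The $m$-th space of $\os E$ is $Q(\Sigma^m\X)$, so
\[
\cof(E \to \os E) \weq \colim_m \Sigma^{-m}C(\Sigma^m\X).
\]
It therefore suffices to show that $C(\Sigma^m\X) \geq (2q+m,2q)$ for $m \geq 1$.

Let $K_\bullet$ be the pointed simplicial set $\Delta^m/\partial\Delta^m$, so that $\Sigma^m\X \weq |K_\bullet \wedge \X|$. By Paragraph~\ref{par:spectra}, we have $C(\Sigma^m\X) \weq |C(K_\bullet \wedge \X)|$. Each $K_r \wedge \X$ has the form $T^q \wedge (Y \sqcup \cdots \sqcup Y)_+$, so $C(K_r \wedge \X) \geq (2q,2q)$ by Theorem~\ref{thm:thom}. Moreover $C(K_r \wedge \X) = 0$ for $r<m$. The $r$-th layer of the skeleton filtration of a simplicial spectrum is the $r$-fold suspension of a retract of its $r$-th term \cite[\S 1.2.4]{HA}. Hence every layer is $\geq (2q+m,2q)$.
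\end{proof}

\begin{cor}
\label{cor:stableloops}
If $E \geq (c,w)$ with $c \geq 0$ and $w \geq 2$, then $\Omega^{1,1}\os E \geq (c,w-1)$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:test}(1), we may assume that $E = \Sigma^{1,1}E'$ with $E' \geq (c,w-1)$. Then $\Omega^{1,1}\os E \weq \os E'$, which is $\geq (c,w-1)$ by Theorem~\ref{thm:stable}.
\end{proof}

\subsection{The main result}
\label{ss:main}

\begin{theorem}
\label{thm:main}
Let $k$ be a perfect field, and let $\X \in O(S^{p,q})$ be a pointed motivic space, where $p-q \geq 2$ and $q \geq 1$. Put $a = \min(2p-1,p+2q-1)$. Then the fibers of the unit maps
\[
\X \longrightarrow Q\X \qquad \text{and} \qquad \X \longrightarrow \Omega^{2i,i}\Sigma^{2i,i}\X \quad (i \geq 1)
\]
lie in $O(S^{a,2q})$.
\end{theorem}

We treat $Q\X$ first. That case tells us how $\Gm$-loops affect weak cellularity, and the finite suspensions then follow by comparing $\X$ with $\Sigma^{2i,i}\X$.

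\begin{proof}
Put $c = p-q$, $w = q$ and $d = \min(2c,c+w)-1$. Then $d \geq 2$ and $O(S^{a,2q}) = O(d,2w)$. Write $F(\mathscr{Y}) = \fib(\mathscr{Y} \to Q\mathscr{Y})$. We use Proposition~\ref{prop:test}(2) without further mention.

\medskip
\noindent {\bf Step 1.} \emph{If $\X \in O(c,w)$ with $c \geq 2$ and $w \geq 1$, then $F(\X) \in O(d,2w)$.}

Let $E = \Si\X$. The unit map factors through maps of simply connected spaces
\[
\X \longrightarrow \Oi E \longrightarrow \Oi\os E = Q\X.
\]
The first map has cofiber $\geq (2c,2w)$ by Proposition~\ref{prop:loops}(2). The second has fiber $\Oi\fib(E \to \os E)$, which is $\geq (c+w-1,2w)$ by Theorem~\ref{thm:stable} and Proposition~\ref{prop:loops}(1). Its cofiber is therefore $\geq (c+w,2w)$ by Proposition~\ref{prop:fibers}(1). So the composite has cofiber $\geq (d+1,2w)$, and Proposition~\ref{prop:fibers}(3) applies.

\medskip
\noindent {\bf Step 2.} \emph{If $\mathscr{Y} \in O(b,v)$ with $b,v \geq 2$, then $\Omega^{1,1}\mathscr{Y} \in O(b,v-1)$.}

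Put $\mathscr{Y}_0 = \mathscr{Y}$ and $\mathscr{Y}_{j+1} = F(\mathscr{Y}_j)$. Since $b,v \geq 2$, Step 1 and induction give $\mathscr{Y}_j \in O(b+j,v)$. By Paragraph~\ref{par:spaces}, the space $\Omega^{1,1}\mathscr{Y}_j$ is $(b+j)$-connective. Consider the fiber sequences
\[
\Omega^{1,1}\mathscr{Y}_{j+1} \longrightarrow \Omega^{1,1}\mathscr{Y}_j \longrightarrow \Omega^{1,1}Q\mathscr{Y}_j \weq \Oi\Omega^{1,1}\os\Si\mathscr{Y}_j.
\]
The base is simply connected, and it is $\geq (b,v-1)$ by Corollary~\ref{cor:stableloops} and Proposition~\ref{prop:loops}(1). Proposition~\ref{prop:fibers}(1) now gives
\[
\nu_{v-1}(\Omega^{1,1}\mathscr{Y}_0) \geq \nu_{v-1}(\Omega^{1,1}\mathscr{Y}_1) \geq \cdots \geq \nu_{v-1}(\Omega^{1,1}\mathscr{Y}_j) \geq b+j
\]
for every $j$. Thus $\nu_{v-1}(\Omega^{1,1}\mathscr{Y}) = \infty$, which proves the claim.

\medskip
\noindent {\bf Step 3.} \emph{Finite suspensions.}

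We have $\Sigma^{2i,i}\X \in O(c+i,w+i)$ by Lemma~\ref{lem:smash}(1). So $F(\Sigma^{2i,i}\X) \in O(d+2i,2w+2i)$ by Step 1. By Step 2, each application of $\Omega^{1,1}$ lowers the second index by one. By Proposition~\ref{prop:fibers}(3) with $\mathscr{E} = \ast$, each application of $\Omega$ lowers the first index by one. Hence
\[
\Omega^{2i,i}F(\Sigma^{2i,i}\X) \in O(d+i,2w+i) \subset O(d+1,2w).
\]
The unit map $\X \to Q\X$ factors as
\[
\X \longrightarrow \Omega^{2i,i}\Sigma^{2i,i}\X \longrightarrow \Omega^{2i,i}Q\Sigma^{2i,i}\X \weq Q\X.
\]
This factorization yields a fiber sequence
\[
\fib(\X \to \Omega^{2i,i}\Sigma^{2i,i}\X) \longrightarrow F(\X) \longrightarrow \Omega^{2i,i}F(\Sigma^{2i,i}\X).
\]
The second map has source in $O(d,2w)$ and target in $O(d+1,2w)$, so its cofiber is $\geq (d+1,2w)$. By Proposition~\ref{prop:fibers}(3), its fiber lies in $O(d,2w)$.
\end{proof}

\subsection{Consequences for homotopy sheaves}
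\label{ss:consequences}

\begin{cor}
\label{cor:sheaves}
With the hypotheses of \textup{Theorem~\ref{thm:main}}, put $d = \min(2(p-q),p)-1$. The maps
\[
\bpi_j(\X) \longrightarrow \bpi_j(\Omega^{2,1}\Sigma^{2,1}\X) \qquad \text{and} \qquad \bpi_j(\X) \longrightarrow \bpi_j(Q\X)
\]
are isomorphisms for $j<d$ and epimorphisms for $j=d$.
\end{cor}

\begin{proof}
Both fibers lie in $O(d,2q)$, so they are $d$-connective.
\end{proof}

\begin{rem}
For $\X = \A^n \setminus 0 \weq S^{2n-1,n}$ with $n \geq 3$, we get $d = 2n-3 \geq n$. So $\pone$-stabilization is surjective on $\bpi_n(\A^n \setminus 0)$ over every perfect field. In characteristic $0$, this is the consequence that is applied to Murthy's conjecture in \cite[\S 7.1]{ABH}.
\end{rem}

\begin{rem}
Two inputs of the original proof appear here as consequences. By Theorem~\ref{thm:stable}, the map $\bpi_0E \to \bpi_0\os E$ is an isomorphism for $E \geq (0,2)$, which is a result of Bachmann and Yakerson \cite{BY,Bac}. The same theorem shows that $\os$ preserves the condition $E \geq (c,q)$, which is due to Levine \cite{Lev}.
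\end{rem}

\end{document}
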